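\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rY}{\mathrm{Y}}
\newcommand{\chG}{\check{G}}
\newcommand{\chB}{\check{B}}
\newcommand{\chN}{\check{N}}
\newcommand{\chT}{\check{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\bu}{\bullet}
\newcommand{\bup}{\bullet_p}
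\newcommand{\red}{\mathrm{red}}
\newcommand{\EG}{\mathrm{EG}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\musupp}{\mathrm{SS}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\title{Wild ramification and the Breuil--M\'ezard Conjecture}
\author{Claude}
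\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feng and Le Hung constructed Breuil--M\'ezard cycles for generic Serre weights of an unramified group over $\Q_p$, and verified the Breuil--M\'ezard equations for generic tame types and small Hodge--Tate weights. We pass to wild ramification. For split groups of every Lie type and $p>2h+1$, we prove the equations for regular principal series types of arbitrary conductor and all regular Hodge--Tate weights.

The cycles in these equations are determined by the crystalline stacks. For every unramified group considered by Feng and Le Hung, we show that they are given by a microlocal formula for all Serre weights, and that they equal the Feng--Le Hung cycles wherever those are defined. The arguments are local, and rest on a trace map built from Wach modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

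This paper takes the Breuil--M\'ezard Conjecture for general reductive groups beyond tame ramification. It strengthens the main theorem of Feng and Le Hung \cite{FLH} in three respects.
\begin{itemize}
\item \emph{The types.} We treat wildly ramified types of any conductor, uniformly for split groups, exceptional ones included.
\item \emph{The weights.} For these types, and for the trivial type, the Hodge--Tate weights are unbounded.
\item \emph{The cycles.} We prove the microlocal description of Breuil--M\'ezard cycles for every Serre weight, with no genericity and without assuming any conjecture.
\end{itemize}

\subsection{The Breuil--M\'ezard Conjecture}

\subsubsection{The equations}
Let $G$ be an unramified reductive group over $\Q_p$, not a torus, which satisfies \cite[Hypothesis 9.1.1]{GHS18}. That is, $G$ has simply connected derived group, connected center, and a twisting element $\rho$. Let $h$ be the largest Coxeter number of its simple factors, $d$ the dimension of its flag variety, and $k=\ol\F_p$.

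Let $\cX$ be the Emerton--Gee stack of ${}^LG$ \cite{EG23,Lin23}. For a dominant weight $\lambda$ and an inertial parameter $\tau$, it contains a potentially crystalline substack $\cX^{\lambda+\rho,\tau}$, whose special fiber has dimension $d$. The Conjecture asks for a homomorphism
\[
\cZ\colon K_0(\Rep_k G(\F_p))\to Z_d(\cX_{\red})
\]
such that
\begin{equation}\label{eq:BM}
\cZ[\ol{W(\lambda)\otimes\sigma(\tau)}]=[\cX^{\lambda+\rho,\tau}_k]
\end{equation}
for all $\lambda$ and $\tau$. Here $W(\lambda)$ is the Weyl module and $\sigma(\tau)$ is the representation of $G(\Z_p)$ attached to $\tau$.

\subsubsection{The theorem of Feng and Le Hung}
Put $h_\lambda=\max_\alpha\langle\lambda,\alpha^\vee\rangle$. Feng and Le Hung define a cycle $\cZ^{\EG}(\sigma)$ for each Serre weight $\sigma$ that occurs in a $2h_\rho$-generic tame type, starting from the microlocal support of a simple $G_1T$-module. Part (1) of \cite[Theorem 1.3.1]{FLH} proves \eqref{eq:BM} for these cycles when $\tau$ is tame and $2h_{\lambda+\rho}$-generic. Part (2) says that, if the Conjecture holds, then $\cZ^{\EG}(\sigma)$ is the true cycle when $\sigma$ is $6h_\rho$-generic. They expect that $3h_\rho$ suffices.

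\subsection{Main results}

\subsubsection{Wild principal series types}
Suppose $G$ is split. Let $\psi\colon\Z_p^\times\to\chT(\ol\Q_p)$ be a homomorphism of finite order, and $\psi^\vee$ the corresponding character of $T(\Z_p)$. For $n\ge2$, we call $\tau=\psi\circ\cyc$ a \emph{regular principal series parameter of conductor $p^n$} if $\psi$ is trivial on $1+p^n\Z_p$ and $\alpha\circ\psi$ is non-trivial on $1+p^{n-1}\Z_p$ for every root $\alpha$ of $\chG$. Its type is
\[
\sigma(\tau)=\Ind_{B(\Z/p^n)}^{G(\Z/p^n)}\psi^\vee ,
\]
the induction to $G(\Z_p)$ of Roche's type \cite{Roc98}. Among the $\psi$ that are trivial on $1+p^n\Z_p$, the regular ones have proportion at least $1-d/p$.

\subsubsection{Main theorem}

\begin{thm}\label{thm:main}
Let $G$ be as above and assume $p>2h+1$.

(1) There is a unique homomorphism $\cZ$ satisfying \eqref{eq:BM} for the trivial parameter $\tau$ and every dominant $\lambda$.

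(2) If $G$ is split, then $\cZ$ satisfies \eqref{eq:BM} for every dominant $\lambda$ and every regular principal series parameter $\tau$ of any conductor $p^n$, $n\geq 2$.

(3) For every Serre weight $\sigma$, the cycle $\cZ(\sigma)$ is obtained from the microlocal support of a simple $G_1T$-module by the formula \eqref{eq:microlocal}. It equals $\cZ^{\EG}(\sigma)$ whenever the latter is defined.
\end{thm}

By (3), the same map $\cZ$ also satisfies all the tame equations of \cite{FLH}. By (1), it is the only possible solution of the Conjecture. So part (2) of \cite[Theorem 1.3.1]{FLH} holds for every $\sigma$ for which it makes sense, and in particular for all $3h_\rho$-generic $\sigma$.

\begin{remark}[The bound on $p$]
A $2h_\rho$-generic type exists only if $p\ge h(2h-1)$. Our hypothesis therefore holds whenever the theorem of \cite{FLH} is non-vacuous.
\end{remark}

\begin{remark}[What is not proved]
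Theorem \ref{thm:main} falls short of the full Conjecture. We do not treat wild types that are supercuspidal or non-regular, wild types of non-split groups, or non-trivial tame types outside the range of \cite{FLH}. We also do not prove that the cycles $\cZ(\sigma)$ are effective.
\end{remark}

\subsection{Comparison to other results}

\subsubsection{Wild types}
For $\GL_2/\Q_p$ the Conjecture is known for all types and weights, mainly by work of Kisin \cite{Kis09} and Pa\v{s}k\={u}nas \cite{Pas15}. In minimal weight, all types are treated over any $p$-adic field by Gee--Kisin \cite{GK14} for $\GL_2$, and by Bartlett--Le Hung--Levin \cite{BLL26} for $\GL_3$. Both use patching. We know of no earlier work on wild types for the other Lie types.

\subsubsection{Tame and crystalline types}
Before \cite{FLH}, very generic tame types were treated for $\GL_n$ in \cite{LLLM23}. For general split groups, Bartlett \cite{Bar23} and Pham--Yin \cite{PY26} study the crystalline equations in bounded weight. They allow ramified base fields, which we do not. Bhatt--Gee--Kisin \cite{BGK26} constrain the reductions of crystalline parameters of any weight.

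\subsection{Discussion of proof and overview of paper}

\subsubsection{Inspirations}
From \cite{FLH} we take the use of equivariant localization to compute flat limits, and the microlocal support map. Wach modules go back to \cite{Wac96,Ber04,BB10}. In the case $\ell\ne p$, stacks of parameters are known to arise as Frobenius traces of Steinberg varieties \cite{BCHN24}, and our trace map is a cycle-theoretic analogue of this.

\subsubsection{The trace map}
A Wach module is a fixed point of a correspondence on $\Gamma$-equivariant bundles over a disc: pull back by Frobenius, then modify. In large weight we have no control of the fixed locus mod $p$, so we study the correspondence itself. In \S\ref{sec:hecke} we show that its top cycles are determined by their equivariant classes in the affine flag variety. In \S\ref{sec:trace} we take virtual fixed points. This gives a map $\Tr$ to $Z_d(\cX_{\red})$, which is a Frobenius-twisted trace for two actions of the extended affine Weyl group. Parts (1) and (3) follow in \S\ref{sec:crys} and \S\ref{sec:micro}.

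\subsubsection{Wild ramification}
The bundles of a fixed wild type form a singular moduli space, on which virtual fixed points are not defined. In \S\ref{sec:wild} we avoid this by letting the monodromy at the center of the disc vary. The price is that we compute only a sum over a packet of types. To separate the terms, we perturb the fixed point equation without changing it mod $p$. Members of the packet then become points of one Artin--Schreier cover. This cover is an affine space, so they contribute equally.

Appendix \ref{app} proves that $\dim\cX_{\red}\le d$, which turns rational equivalences into equalities of cycles.

\section{Notation and generalities}

\subsection{Coefficients}
Let $E/\Q_p$ be a sufficiently large finite extension with ring of integers $\cO$. Special fibers are taken over $k$, and Chow groups have rational coefficients. We use the compatibilities of refined Gysin maps and specialization from \cite[Chapters 6 and 20]{Ful98}, also equivariantly.

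An \emph{integral point} of a finite type $\cO$-scheme is a point over the ring of integers $\cO'$ of a finite extension of $E$. If a closed subset of the generic fiber contains no integral point, then its closure misses the special fiber. Removing it does not affect any specialization.

\subsection{Reductive groups}
We follow the conventions of \cite[\S2]{FLH}. The roots of $\chB=\chT\chN$ are negative. Put $\cB=\chG/\chB$, $l=\dim\chT$, $X=X^*(T)=X_*(\chT)$ and $\wt W=X\rtimes W$, and let $\Omega\subset\wt W$ be the group of length zero elements. Frobenius acts on $\chG$ by a pinned automorphism $\pi^{-1}$, and we put $\varphi(t^\mu w)=t^{p\pi^{-1}\mu}\pi^{-1}(w)$.

For $f\in\Z[X]$ put $\mathcal A(f)=\sum_w\sgn(w)w(f)$. Write $a_\kappa=\mathcal A(t^\kappa)$, so that $\chi(\lambda)=a_{\lambda+\rho}/a_\rho$ is the Weyl character.

\subsection{Equivariant classes}
Let $\Fl$ be the affine flag variety of $\chG_k$. Localization writes each class in $\CH^{\chT}_*(\Fl)$ uniquely as $\sum_{x\in\wt W}f_x[x]$, with $f_x$ a rational function in the characters of $\chT$. As in \cite[\S5.6]{FLH}, such sums carry two commuting actions
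\[
\wt w\cdot\sum f_x[x]=\sum \wt w(f_x)[\wt wx],\qquad \Big(\sum f_x[x]\Big)\bu\wt w=\sum f_x[x\wt w].
\]
Let $\beta$ be the product of the positive roots. Then $[\cB]=\beta^{-1}\sum_w\sgn(w)[w]$. So for $w\in W$ and $f,f'\in\Z[X]$,
\begin{equation}\label{eq:flag}
w\cdot[\cB]=[\cB],\qquad [\cB]\bu w=\sgn(w)[\cB],\qquad
f\cdot[\cB]\bu f'=\beta^{-1}\sum_{w}\sgn(w)\,f\,w(f')\cdot[w].
\end{equation}

The microlocal support map $\musupp$ of \cite[\S7.3]{FLH} sends the trivial module to $[\cB]$, and takes the wall-crossing action of $\wt W$ to the action $\bu$. We only need the consequence
\begin{equation}\label{eq:SS}
\musupp\big(\chi(u\bup0)\big)=[\cB]\bu u\qquad(u\in\wt W).
\end{equation}

\subsection{The cyclotomic disc}
Write $\Gamma=\Z_p^\times=\Delta\times\gamma^{\Z_p}$ with $\gamma=1+p$. Let $a\in\Gamma$ and $\varphi_0$ act on $\Z_p[[\eta]]$ by raising $1+\eta$ to the powers $a$ and $p$. The ring of $\Delta$-invariants is $\Z_p[[v]]$, where
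\[
v=\sum_{a\in\Delta}\big((1+\eta)^a-1\big)
\]
is a unit times $\eta^{p-1}$.

Put $q_0=v$. For $j\ge1$ let $q_j$ be the minimal polynomial of the value of $v$ at $\eta=\zeta_{p^j}-1$. It is Eisenstein of degree $p^{j-1}$, and $q_1=v+p$. Up to units, $\varphi_0(q_0)=q_0q_1^{p-1}$ and $\varphi_0(q_j)=q_{j+1}$.

The automorphism $\gamma$ permutes the zeros of $q_j$ cyclically. At each of them, $\gamma^{p^{j-1}}$ multiplies the local coordinate $\log(1+\eta)$ by $(1+p)^{p^{j-1}}$. The unit $\gamma(v)/v$ is $1$ modulo $q_1$ and $(1+p)^{p-1}$ modulo $v$. Hence $\gamma(v)\equiv v-v^2+\cdots$ modulo $p$.

\begin{lemma}\label{lem:gamma}
There is $c\in\F_p^\times$ such that in $\F_p(\!(v)\!)$,
\[
(\gamma-1)v^j=\begin{cases}
O(v^{j+p}),\ \text{a series in }v^p, & j\equiv0 \bmod p,\\
v^{j+1}+cv^{j+2}+\cdots, & j\equiv-1\bmod p,\\
-jv^{j+1}+\cdots, & \text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
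Write $\gamma(v^{-1})=v^{-1}+1+cv+\cdots$. Only $c\ne0$ needs proof. Let $\eta_0$ be a uniformizer of $k[[\eta]]$ with $\eta_0^{p-1}=v$. The form $\omega=\eta_0^{-p}\,d\log(1+\eta)$ is $\Delta$-invariant, so $\omega=(av^{-2}+bv^{-1}+\cdots)dv$ with $a\neq0$. The Cartier operator sends $\omega$ to $\eta_0^{-1}d\log(1+\eta)$, which has non-zero residue, so $b\ne0$.

Now $\gamma^*\omega/\omega=(\gamma\eta_0/\eta_0)^{-p}$ is $1$ modulo $v^p$. So the coefficient of $dv$ in $\gamma^*\omega-\omega$ vanishes. This coefficient is $-(b+ac)$.
\end{proof}

\subsection{Loop groups}
Fix $n\geq1$. For an $\cO$-algebra $R$, let $\mathfrak S_R$ be the completion of $R[v]$ along $Q=q_0\cdots q_n$, and put $L\chG(R)=\chG(\mathfrak S_R[1/Q])$. Let
\[
K\supset I\supset I^+\supset K^+
\]
consist of the elements of $\chG(\mathfrak S_R)$ whose value at $v=0$ lies in $\chG$, $\chB$, $\chN$, $\{1\}$ respectively. These groups are preserved by $\gamma$ and by $\varphi:=\pi^{-1}\varphi_0$.

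The quotient $L\chG/I$ is ind-projective with special fiber $\Fl$. Its generic fiber is the product of an affine flag variety at $v=0$ and affine Grassmannians at the other zeros of $Q$.

For $g\in K$ and $x\in L\chG$, and over $k$ for any $g\in L\chG$, we write
\[
g'=x^{-1}\varphi(g)\gamma(x),\qquad \partial(g,x)=g'g^{-1}.
\]
The substitution
\begin{equation}\label{eq:gauge}
(g,x)\mapsto\big(y_1^{-1}g\gamma(y_1),\ \varphi(y_1)^{-1}xy_2\big)
\end{equation}
replaces $g'$ by $y_2^{-1}g'\gamma(y_2)$. When $y_1=y_2$, it conjugates $\partial$.

Suppose that $p$ is nilpotent in $R$, that $g$ is pro-unipotent modulo nilpotents, and that $g'=g$. Let Frobenius act on the trivial torsor over $R(\!(v)\!)$ through $x^{-1}$, and $\gamma$ through $g$. Extending scalars to $R(\!(\eta)\!)$ gives an \'etale $(\varphi,\Gamma)$-module, that is, a point of $\cX(R)$.

The dictionary between such modules and parameters can be altered by a pinned automorphism of $\chG$. In agreement with \cite[Appendices B, C]{FLH}, we fix it so that for ${}^LT$-valued modules $x=q_1^\kappa$ has Hodge type $\kappa$, and $x=v^\kappa$ has inertial weight $\kappa$ mod $p$. For split $G$, signs are chosen so that these are $\kappa\circ\cyc$ on inertia.

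\part{A trace map on equivariant cycles}

\section{The Hecke correspondence}\label{sec:hecke}

In this section we work over $k$. We state the result in \S\ref{ssec:top}, and prove it by comparison with a correspondence that has more symmetry.

\subsection{Top cycles}\label{ssec:top}
Let
\[
\rH=\{(g,xI)\in I^+\times\Fl \colon g'\in I^+\}.
\]
Over a Schubert variety, the condition depends only on $g$ modulo a deep congruence subgroup. We tacitly replace $I^+$, and similar groups, by such finite-dimensional quotients. A \emph{top cycle} on $\rH$ is a cycle of dimension $\dim I^++d$. The torus $\chT$ acts on $\rH$ through $y_1$ in \eqref{eq:gauge}, and we parametrize this action so that it is left translation on $\Fl$. An invariant top cycle has a class in $\CH^{\chT}_*(I^+\times\Fl)\cong\CH^{\chT}_*(\Fl)$.

\begin{prop}\label{prop:top}
We have $\dim\rH\le\dim I^++d$, and a top cycle is determined by its class. The group $M\subset\CH_d^{\chT}(\Fl)$ of these classes contains $t^\mu\cdot[\cB]$ for every $\mu\in X$.
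\end{prop}

\subsection{Frobenius descent}
Give the monomial $v^j$ in the root space of $\alpha$ the \emph{depth} $j-(2+1/h)\langle\rho,\alpha\rangle$, and in a torus direction the depth $j$. The monomials of depth $\ge r$, resp.\ $>r$, define Moy--Prasad groups $I'_r$, resp.\ $I'_{r+}$. Root monomials have non-integral depth, so $I'=I'_0$ is an Iwahori subgroup and $I'_1/I'_{1+}=\Lie\chT$. We have $y^{-1}\gamma(y)\in I'_{1+}$ for $y\in I'$.

Call a monomial \emph{$p$-divisible} if $p\mid j$. Since $p>2h$, the $p$-divisible monomials of positive depth are exactly those of $\varphi(\Lie I^+)$, and they all have depth $>2$.

\begin{lemma}\label{lem:descent}
For a large integer $R$, the map
\[
\Phi\colon I'/I'_R\times I^+\to I'_{1+}/I'_R,\qquad (y,g)\mapsto y^{-1}\varphi(g)\gamma(y)
\]
is smooth, and its non-empty fibers are connected.
\end{lemma}

\begin{proof}
By $I'$-equivariance, it is enough to consider the points $(1,g)$ and the fibers through them. The differential at $(1,g)$ is
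\[
(Y,Z)\mapsto(\gamma-1)Y+(\Ad\varphi(g)-1)\gamma Y+\varphi(Z).
\]
Take $Y$ in the span of the monomials that are not $p$-divisible, and work modulo $\varphi(\Lie I^+)$. By Lemma \ref{lem:gamma}, the leading term of $\gamma-1$ sends each such monomial to the next one in the same direction. In each direction, the first monomial of positive depth is not $p$-divisible. So $\gamma-1$ is a bijection onto $\Lie I'_{1+}/\varphi(\Lie I^+)$, and its inverse lowers depth by at most $2$. The second term raises depth by more than $2$. Hence the differential is surjective.

The fiber through $(1,g)$ consists of the $(y,g_1)$ with
\begin{equation}\label{eq:fiber}
y\varphi(g)\gamma(y)^{-1}\equiv\varphi(g_1)\mod I'_R .
\end{equation}
The connected group $I$ acts on it, multiplying $y$ on the left by $\varphi(I)$. We claim that each orbit contains a point with $y\in I'_{R-2}$.

If not, choose $y$ in the orbit of maximal depth $r$, so $0<r<R-2$. Write $y$ as an ordered product of root elements and a torus element, with coordinates $Y\in\Lie I'_r$. By maximality, $Y$ contains a monomial $v^j$ of depth $r$ with $p\nmid j$. The coordinates of $y\gamma(y)^{-1}$ agree with $(1-\gamma)Y$ in depths $<2r+1$. On the other hand, $y$ commutes with $\varphi(g)$ modulo $I'_{(r+2)+}$. So \eqref{eq:fiber} shows that these coordinates are $p$-divisible in depths $\le r+2$.

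If $j\not\equiv-1$, this contradicts Lemma \ref{lem:gamma} in depth $r+1$. If $j\equiv-1$, then $v^{j+1}$ is $p$-divisible, so $r+1>2$ and $r+2<2r+1$. We then get a contradiction in depth $r+2$. The claim follows.

For $y\in I'_{R-2}$, equation \eqref{eq:fiber} reads $y\gamma(y)^{-1}\equiv\varphi(g_1g^{-1})$. This is a linear condition on $Y$, and it determines $g_1$ up to a connected group. So the fiber is connected.
\end{proof}

\subsection{Proof of Proposition \ref{prop:top}}
Let
\[
\rR=\{(s,xI)\in I'_1\times\Fl\colon x^{-1}s\gamma(x)\in I^+\},
\]
and let $\rR^c$ be its fiber over $c\in I_1'/I'_{1+}$. Then $\rH$ is the pullback of $\rR^0$ along $\varphi$. The group $I'$ acts on each $\rR^c$ by $(s,x)\mapsto(y^{-1}s\gamma(y),y^{-1}x)$. A subscript $\wt w$ will denote the part lying over the cell $I'\wt wI/I$.

\subsubsection{The strata}
For a root $\alpha$, let $n_\alpha$ be the lowest exponent in the $\alpha$-part of $\wt wI\wt w^{-1}$ minus that of $I'$. Then $n_{-\alpha}=-n_\alpha$, and the cell has dimension $\sum\max(n_\alpha,0)$. The fiber of $\rR$ over $\wt w$ is the group $I'_1\cap\wt wI^+\wt w^{-1}$, of codimension $\sum\max(n_\alpha-1,0)$ in $I_1'$.

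So $\rR_{\wt w}$ is smooth over $I'_1/I'_{1+}$, with irreducible fibers of dimension $\dim I'_{1+}+d_{\wt w}$, where
\[
d_{\wt w}=\#\{\alpha\colon n_\alpha>0\}\le d.
\]
The pullback of $\rR^0_{\wt w}$ along $\Phi$ is isomorphic to $I'/I'_R\times\rH_{\wt w}$. By Lemma \ref{lem:descent}, $\rH_{\wt w}$ is smooth and irreducible of dimension $\dim I^++d_{\wt w}$. This proves the dimension bound. The closures of the $\rH_{\wt w}$ with $d_{\wt w}=d$ form a basis of the top cycles.

\subsubsection{Independence}
The stratum $\rH_{\wt w}$ contains the fixed point $(1,\wt w)$. Its normal space there, inside $I^+\times I'\wt wI/I$, is $I'_1/(I'_1\cap\wt wI^+\wt w^{-1})$, and all weights of this space are roots. So the class of its closure has non-zero coefficient at $[\wt w]$. All its other terms come from the boundary of the cell. Hence these classes are linearly independent.

\subsubsection{The classes $t^\mu\cdot[\cB]$}
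Gysin pullback maps the top cycles of $\rR$ to those of $\rH$, and to those of each $\rR^c$. These maps preserve classes in $\CH^{\chT}_d(\Fl)$. They are unitriangular in the bases of strata, hence bijective. So we may compute $M$ on any $\rR^c$.

Choose $c$ with $\alpha(c)\notin\F_p$ for all roots $\alpha$. Twisted conjugation by a root element with coordinate $av^j$ changes the coefficient of $v^{j+1}$ in $s$ by $(\alpha(c)-j)a$, and otherwise changes only deeper terms. Successive approximation therefore gives a $\chT$-equivariant morphism $s\mapsto y(s)\in I'$, trivial on $L\chT$, with $y(s)^{-1}s\gamma(y(s))\in L\chT$ to any prescribed depth. The pairs $(s,x)$ with $x\in y(s)v^\mu\cB$ form a top cycle on $\rR^c$ of class $t^\mu\cdot[\cB]$. \qed

\section{Virtual fixed points}\label{sec:trace}

\subsection{Reduction to finite level}
Let $P$ be $I$ or $K$, or over $k$ any parahoric containing $I$. Let $x$ range over a bounded family. Over $\cO$ this means that $(q_1\cdots q_n)^bx^{\pm1}$ is integral in a faithful representation of ${}^LG$, for a fixed $b$.

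A \emph{level} is a $\gamma$-stable normal congruence subgroup $J$ of $P$, contained in the pro-unipotent radical $P^+$, such that $j\mapsto x^{-1}\varphi(j)x$ preserves $J$ and is topologically nilpotent whenever $p$ is nilpotent. Over $k$, all deep principal congruence subgroups are levels. Over $\cO$, we take the kernel of reduction modulo $q_0^{b_0}\cdots q_n^{b_n}$ with $b_0\gg b_1\gg\cdots\gg b_n\gg0$.

The map $\partial$ descends to a map of finite type schemes, from the pairs $(g,x)\in P/J\times L\chG/J$ with $x$ bounded to $P/J$. Let $\cH$ be a closed subscheme of these pairs, stable under the diagonal action of $P$, on which $g$ is residually pro-unipotent. Put
\[
\cF(\cH)=\big[\{\partial=1\}\cap\cH\ \big/\ (P/J)\big].
\]

\begin{lemma}\label{lem:level}
The $p$-adic completion of $\cF(\cH)$ is the stack of exact solutions of $g'=g$ lying over $\cH$, modulo $P$. Its map to $\cX$ is representable and proper.
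\end{lemma}

\begin{proof}
If $g'\in Jg$, then $\tilde g\mapsto x^{-1}\varphi(\tilde g)\gamma(x)$ is a contraction of $Jg$, so it has a unique fixed point. Similarly $j\mapsto x^{-1}\varphi(j)^{-1}xj$ is a bijection of $J$. So dividing $x$ by right translation by $J$ is the same as dividing by $\varphi$-conjugation, as in \cite{PR09}. This proves the first claim.

The fiber over a $(\varphi,\Gamma)$-module classifies $P$-lattices in it on which Frobenius has bounded poles, subject to closed conditions. For $\GL_n$, lattices of bounded height form a projective scheme \cite{PR09,EG23}. The general case follows using a faithful representation, because $\GL_n/\chG$ is affine and $K/I$ and $P/I$ are projective.
\end{proof}

\subsection{The trace map}
Now work over $k$. Let $\wt\rH_P$ be the space of pairs with $g,g'\in P^+$, with the action \eqref{eq:gauge} of $P\times P$. Thus $\wt\rH_I$ is an $I$-torsor over $\rH$.

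\begin{defn}
For a $P\times P$-equivariant class $c$ on $\wt\rH_P$, restrict to the diagonal $P$ and apply the Gysin map $\partial^!$ of $\{1\}\to P^+/J$. We define $\Tr_P(c)$ as the pushforward of the result to $\cX_{\red}$.
\end{defn}

This does not depend on the level. Indeed, passing to $J'\subset J$ replaces $\wt\rH_P$ by a $(J/J')^2$-torsor. Over the zero locus at level $J$, the remaining equation has values in $J/J'$, and by contraction it is an isomorphism along the first factor.

For a top cycle on $\rH$, the class $\Tr_I$ has dimension $d$. By Propositions \ref{prop:top} and \ref{prop:dim}, we obtain a homomorphism
\[
\Tr\colon M\to Z_d(\cX_{\red}).
\]

\subsection{Change of parahoric}
We use the standard Springer operations; compare \cite{CG10}. Let $A_1$ be Gysin restriction to $\{g\in P^+\}$, followed by pushforward along $P/I$ to a class that is $P$-equivariant in the variable $y_1$. Define $A_2$ in the same way using $g'$ and $y_2$. These operations commute. Their outputs can again be viewed as $I\times I$-equivariant classes on $\wt\rH_I$.

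Let $c$ be an $I\times P$-equivariant class on $\{g'\in P^+\}$. Then
\begin{equation}\label{eq:change}
\Tr_I(c)=\Tr_P(A_1c).
\end{equation}
To see this, factor $\partial^!$ through $\{1\}\subset P^+\subset I^+$. As $g'\in P^+$, the first Gysin map is restriction to $\{g\in P^+\}$. The map to $\cX$ factors through the quotient by the diagonal $P$. Pushforward to that quotient commutes with the second Gysin map. It is the base change of the pushforward in $A_1$, because $(P\times P)/(I\times P)=P/I$. The same argument applies with the two variables exchanged.

If $c$ is a $K\times K$-equivariant class on $\wt\rH_K$, then $A_1$ multiplies it by the integral over $\cB$ of the Euler class of $\Lie\chN$. This is the cotangent bundle, so
\begin{equation}\label{eq:hyper}
\Tr_I(c)=(-1)^d|W|\,\Tr_K(c).
\end{equation}

\begin{prop}[Trace property]\label{prop:trace}
For $c\in M$ and $\wt w\in\wt W$, the classes $c\bu\wt w$ and $\varphi(\wt w)\cdot c$ lie in $M$, and
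\[
\Tr(c\bu\wt w)=\Tr(\varphi(\wt w)\cdot c).
\]
\end{prop}

\begin{proof}
It suffices to treat generators of $\wt W$. An element of $\Omega$ normalizes $I$, so it may be used as $y_1$ or $y_2$ in \eqref{eq:gauge}. Using it as both conjugates $\partial$ and does not change the $(\varphi,\Gamma)$-module. This proves the claim for $\Omega$.

Let $s$ be a simple affine reflection, $P$ its minimal parahoric, and $\alpha$ the weight of $I^+/P^+$. The tangent weight of $P/I$ at the base point is $-\alpha$. The classes $A_1c$ and $A_2c$ are top cycles, and by \eqref{eq:change} both have trace $\Tr_P(A_1A_2c)$. It remains to compute them in $\CH^{\chT}_*(\Fl)$.

The operation $A_2$ multiplies $[x]$ by $x(\alpha)$ and then replaces it by $[xP/I]=([xs]-[x])/x(\alpha)$. So $A_2c=c\bu s-c$.

In $A_1$, restriction to $P^+$ does not change the class. Pushforward along $P/I$ is the divided difference $(\varphi(s)\cdot c-c)/\pi^{-1}(\alpha)$. Inclusion of $P^+$ in $I^+$ multiplies by $\pi^{-1}(\alpha)$. So $A_1c=\varphi(s)\cdot c-c$.
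\end{proof}

\part{Applications to the Breuil--M\'ezard Conjecture}

\section{Crystalline parameters}\label{sec:crys}

We recall the Hodge theory that we need, give a criterion for a flat family to compute potentially crystalline cycles, and prove Theorem \ref{thm:main}(1).

\subsection{Wach lattices}
Let $V$ be a $p$-adic representation of $G_{\Q_p}$. A \emph{Wach lattice of level $n$} is a $\Gamma$-stable $\Z_p[[\eta]][1/p]$-lattice $N$ in its $(\varphi,\Gamma)$-module such that $1+p^n\Z_p$ acts trivially on $N/\eta N$ and $\varphi^*N[1/q_n]=N[1/q_n]$. The following is a variant of results in \cite{Wac96,Ber04,BB10}.

\begin{lemma}\label{lem:wach}
Such a lattice exists if and only if $V$ becomes crystalline over $\Q_p(\zeta_{p^n})$, and it is then unique. The inertial type of $V$ is the $\Gamma$-module $N/\eta N$. The Hodge--Tate weights give the position of $N$ relative to $\varphi^*N$ at $q_n$.
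\end{lemma}

\begin{proof}
Suppose $V$ becomes crystalline over $\Q_p(\zeta_{p^n})$, with filtered module $D$. By \cite{Ber08}, its $(\varphi,\Gamma)$-module over the Robba ring is a modification of the constant bundle with fiber $D$. The modification takes place at the zeros of $q_j$ for $j\gg0$, using the Frobenius translates of the lattice defined by the Hodge filtration. This filtration is defined over $\Q_p(\zeta_{p^n})$, so we can make the modification for all $j\ge n$. We get a bundle on the open unit disc. Gluing it to the overconvergent $(\varphi,\Gamma)$-module, as in \cite[Lemma 1.3.13]{Kis06}, gives a lattice $N$ with the stated properties.

Conversely, let $N$ be given. Its completion at $\eta=0$ has a unique $\Gamma$-equivariant trivialization lifting the identity of $D=N/\eta N$. This commutes with $\varphi$. By Dwork's trick it converges near $0$ and extends over the open disc, with zeros and poles of bounded order at the $q_j$ for $j\ge n$. By \cite[Th\'eor\`eme 3.6]{Ber02}, $V$ becomes crystalline over $\Q_p(\zeta_{p^n})$ with module $D$. The lattices at these $q_j$ are Frobenius translates of one another, so they are determined by those with $j\gg0$. Hence $N$ is the lattice constructed above.
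\end{proof}

The construction is exact and compatible with tensor products and coefficients, so it applies to $L$-parameters. For a parameter over $\cO'$, we can glue $N$ to the integral $(\varphi,\Gamma)$-module. This gives a torsor on the punctured spectrum of a two-dimensional regular local ring, and such a torsor extends over the closed point.

\subsection{Flat families}
Let $P$ be $I$ or $K$. Let $\cH$ be a flat $\cO$-scheme with an action of $P/J$ and an equivariant map to the space of pairs, which is a closed immersion on special fibers. Assume that $g$ is residually pro-unipotent, that $\partial$ has values in $P^+/J$, and that $\cH_E$ is Cohen--Macaulay of dimension $\dim P^+/J+\dim P/J+d$. Lemma \ref{lem:level} applies to the completion $\cF$ of $\cF(\cH)$.

\begin{lemma}\label{lem:flat}
Let $\cX'$ be the union of finitely many distinct stacks $\cX^{\kappa,\tau}$ with $\kappa$ regular. Suppose that $\cF(A)\to\cX(A)$ is fully faithful with image in $\cX'(A)$ for every finite flat $\cO$-algebra $A$, and that its image contains all integral points of $\cX'$. Then $\partial^![\cH_k]$ pushes forward to $\sum[\cX_k^{\kappa,\tau}]$. Each summand is the pushforward of the specialization of the corresponding part of $\partial^![\cH_E]$.
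\end{lemma}

\begin{proof}
The rigid generic fiber of $\cX'$ is reduced of dimension $d$ \cite{Bal12}. The generic fiber of $\cF$ maps to it by a proper surjective monomorphism, hence isomorphically.

So, after removing components without integral points, the locus $\partial=1$ in $\cH_E$ has the expected dimension. As $\cH_E$ is Cohen--Macaulay, $\partial^![\cH_E]$ is its fundamental class. Gysin maps commute with specialization. Therefore $\partial^![\cH_k]$ is the class of the special fiber of the flat part of $\cF$.

Finally, a proper map of flat $p$-adic formal stacks which is an isomorphism on generic fibers pushes the cycle of the special fiber to the cycle of the special fiber. Apply this over each $\cX^{\kappa,\tau}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}
Take $n=1$ and let $\kappa$ be regular dominant. For $g\in K^+_E$ we have $\varphi(g)\equiv1$ modulo $q_1$. So on the formal neighborhood of $q_1$ there is a unique $y\equiv1$ with $y^{-1}\varphi(g)\gamma(y)=1$. The lattices of type $\kappa$ at $q_1$ that are stable under $\varphi(g)\gamma$ form the flag variety $y\chG q_1^\kappa$. Indeed, $\chG q_1^\kappa$ is the fixed locus of loop rotation in the Schubert cell.

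Let $\cH$ be the flat closure of the set of pairs $(g,x)$ such that $x$ is invertible at $q_0$ and defines such a lattice at $q_1$. It is stable under $K\times K$, and $g'\in K^+$ on it. By Lemma \ref{lem:wach}, it satisfies the hypotheses of Lemma \ref{lem:flat} for the crystalline stack $\cX^\kappa$. Thus $\Tr_K[\cH_k]=[\cX_k^\kappa]$.

We now compute the class of $\cH_k$ in $M$. Restricting to $g=1$ and specializing gives the class $\beta^{-1}\sum_w\sgn(w)[t^{w\kappa}]$ on the affine Grassmannian. We pull this back to $\Fl$ and multiply by the Euler class $(-1)^d\beta$ of $I^+/K^+$. The result is $(-1)^da_\kappa\cdot[\cB]$. So \eqref{eq:hyper} gives $\Tr(a_\kappa\cdot[\cB])=|W|\,[\cX_k^\kappa]$.

By Proposition \ref{prop:trace} and \eqref{eq:flag}, the function $\mu\mapsto\Tr(t^\mu\cdot[\cB])$ is alternating under $W$. Define $\cZ$ on $\Z[X]^W$ by $\cZ(\chi(\lambda))=[\cX_k^{\lambda+\rho}]$. We conclude that
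\begin{equation}\label{eq:master}
\Tr(f\cdot[\cB]\bu f')=\cZ\big(\mathcal A(f\,\varphi(f'))/a_\rho\big)\qquad\text{for all }f,f'\in\Z[X].
\end{equation}

If $f'$ is $W$-invariant, then $f\cdot[\cB]\bu f'=ff'\cdot[\cB]$ by \eqref{eq:flag}. So $\cZ$ kills the ideal generated by the elements $\varphi(f')-f'$ with $f'\in\Z[X]^W$. Restriction to $G(\F_p)$ also kills this ideal. By Steinberg's tensor product theorem and induction on the highest weight, the quotient ring is spanned by the simple characters indexed by $X_1^*(T)/(\varphi-1)X^0(T)$. These restrict to the distinct Serre weights \cite[\S9.2]{GHS18}. Hence the quotient is $K_0(\Rep_kG(\F_p))$. This proves both existence and uniqueness. \qed

\section{Microlocal description of the cycles}\label{sec:micro}

In this section we prove Theorem \ref{thm:main}(3).

\subsection{A formula for every Serre weight}
Let $C_0$ be the lowest $p$-alcove. Every Serre weight can be written as $\sigma=F(\pi^{-1}(u)\bup(\xi-\rho))$, where $u\in\wt W$ is restricted, $\xi-\rho\in\ol C_0$, and the highest weight lies in the upper closure of the alcove $\pi^{-1}(u)\bup C_0$.

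\begin{prop}
With this notation,
\begin{equation}\label{eq:microlocal}
\cZ(\sigma)=\Tr\big(t^\xi\cdot\musupp[\widehat L_1(u\bup0)]\big).
\end{equation}
\end{prop}

\begin{proof}
Write the character of $L(u\bup0)$ as $\sum m_{u'}\chi(u'\bup0)$. By \eqref{eq:SS}, the class in \eqref{eq:microlocal} is $\sum m_{u'}\,t^\xi\cdot[\cB]\bu u'$, which lies in $M$. By Proposition \ref{prop:trace} and \eqref{eq:master}, its trace is
\[
\sum m_{u'}\Tr\big(t^{\varphi(u')\xi}\cdot[\cB]\big)=\cZ\Big(\sum m_{u'}\,\chi\big(\pi^{-1}(u')\bup(\xi-\rho)\big)\Big).
\]
By the translation principle \cite[II.7.11, II.7.15]{Jan03}, the last sum is the character of $L(\pi^{-1}(u)\bup(\xi-\rho))$.
\end{proof}

\subsection{Comparison with the cycles of Feng and Le Hung}
Suppose that $\sigma$ occurs in the tame type $R(w,\mu)$, with $\mu$ a $2h_\rho$-generic weight in the lowest alcove. Choose $(u,\xi)$ compatibly with $(w,\mu)$. For $\wt w\in\Adm^{\mathrm{reg}}(\rho)$, let $\rY(\wt w)$ be the reduced closure of
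\[
\{xI\in t^\mu wI\wt wI/I\colon v^2x^{-1}dx/dv\in\Lie I\}.
\]
This is the translate by $t^\mu w$ of a $d$-dimensional component of the model in \cite{FLH}. Their transfer map sends it to an irreducible cycle $[\cC_{\sigma(\wt w)}]$ \cite[Theorem 10.1.3]{FLH}.

Specialization inside $\Fl$ preserves equivariant classes. So the definition of $\cZ^{\EG}(\sigma)$ in \cite[\S\S10.3, 10.5]{FLH} provides coefficients $n_{\wt w}$ with
\[
t^\xi\cdot\musupp[\widehat L_1(u\bup0)]=\sum n_{\wt w}[\rY(\wt w)],\qquad
\cZ^{\EG}(\sigma)=\sum n_{\wt w}[\cC_{\sigma(\wt w)}].
\]
In view of \eqref{eq:microlocal}, the next lemma completes the proof of Theorem \ref{thm:main}(3).

\begin{lemma}
We have $[\rY(\wt w)]\in M$ and $\Tr[\rY(\wt w)]=[\cC_{\sigma(\wt w)}]$.
\end{lemma}

\begin{proof}
Let $xI$ be a $k$-point of $\rY(\wt w)$. The lattice $\mathfrak l=\Ad(x)\Lie I$ is stable under $v^2d/dv$. It lies between $v^{h_\rho}\mathfrak l_0$ and $v^{-h_\rho}\mathfrak l_0$, where $\mathfrak l_0=\Ad(t^\mu w)\Lie I$. By Taylor's formula, $\gamma$ is a $k[[v]]$-combination of powers of $v^2d/dv$, plus an operator that raises valuations by at least $p>2h_\rho$. So $\mathfrak l$ is $\gamma$-stable.

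Thus $x^{-1}\gamma(x)$ normalizes $\Lie I$. It lies in the neutral component of the loop group, hence in $I$. Its image in $\chT(k)$ has $p$-power order, because $x^{-1}\gamma^{p^j}(x)\to1$. Therefore $x^{-1}\gamma(x)\in I^+$.

By genericity, $(t^\mu w)^{-1}\varphi(I^+)t^\mu w$ is trivial modulo $v^{2h_\rho+1}$. Hence $g\mapsto x^{-1}\varphi(g)x$ is a contraction of $I^+$. It follows that $I^+\times\rY(\wt w)$ is a top cycle on $\rH$, and that $\partial$ is an isomorphism in the variable $g$. So $\Tr[\rY(\wt w)]$ is the pushforward of the fundamental class of $[\wt\rY/_\varphi I]$, where $\wt\rY\subset L\chG$ is the preimage of $\rY(\wt w)$.

By \cite[Proposition B.1.6]{FLH}, this stack maps by a monomorphism to the stack of \'etale $\varphi$-modules over $k(\!(v)\!)$. That statement involves only $\varphi_0(v)=v^p$, so it applies to our variable $v$. The proper map to $\cX$ is therefore a closed immersion.

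It remains to identify the image. Write $\sigma(\wt w)=F(\kappa-\rho)$. By \cite[\S C.4]{FLH}, a general point has a representative $x$ with
\[
\varphi(\wt u)x\wt u^{-1}\in v^\kappa\chT\cdot w_0(L\chN)w_0,
\]
for a fixed $\wt u\in\wt W$. The solution $g$ is the limit of the iterates of $g\mapsto g'$ starting from $1$. So $\wt ug\gamma(\wt u)^{-1}$ lies in the loop group of the same Borel. As in \emph{loc.\ cit.}, the parameter is then ${}^LB$-valued of inertial weight $\kappa$, and so lies on $\cC_{\sigma(\wt w)}$. Both stacks are irreducible of dimension $d$, so they coincide.
\end{proof}

\section{Wild principal series types}\label{sec:wild}

In this section $G$ is split, and we prove Theorem \ref{thm:main}(2). In \S\ref{ssec:packet} and \S\ref{ssec:brauer} we prove the sum of the equations \eqref{eq:BM} over a packet of types. In \S\ref{ssec:separate} we separate the terms.

Let $\tau=\psi\circ\cyc$ be regular of conductor $p^n$, and put $m=n-2$ and $\kappa=\lambda+\rho$. Choose $\mu\in X$ with $\psi|_\Delta=\mu|_\Delta$, and put
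\[
\vartheta=\psi(\gamma),\qquad\vartheta_1=\vartheta^{p^m},\qquad e_j=\zeta_{p^j}-1,\qquad e=e_{m+1}.
\]
Then $|\alpha(\vartheta)-1|=|e|$ for all roots $\alpha$. The element $\vartheta_1$ is regular of order $p$. Its stabilizer in $W$ is trivial, since $\chG$ has simply connected derived group.

The \emph{packet} is $\Sigma=\vartheta\cdot\chT[p^m]$. For $\vartheta'\in\Sigma$, let $\tau(\vartheta')$ be the parameter obtained by replacing $\vartheta$ with $\vartheta'$. We fix an isomorphism $\chT\cong\mathbf G_m^l$ and do arithmetic coordinatewise. For $g\in I$, we write $z$ for the image of $g(0)$ in $\chT$.

\subsection{The sum over a packet}\label{ssec:packet}

\subsubsection{Prescribing one monodromy}
The \emph{monodromy of $g$ at $q_j$} is
\[
\Nm_j(g)=g\,\gamma(g)\cdots\gamma^{p^{j-1}-1}(g)\mod q_j .
\]
Applying $\gamma$ conjugates it. So for a class function $c$ on $\chG$, the value $c(\Nm_j g)$ is $\gamma$-invariant, and is thus a regular function on $I$. Setting $v=0$ shows that it is congruent to $c(z^{p^{j-1}})$ modulo $p$.

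As $p\nmid|W|$, there is a $W$-equivariant morphism $\ell\colon\chT\to\Lie\chT$ with $\ell(1)=0$ and derivative the identity at $1$. Let $F_1,\dots,F_l$ be basic invariants on $\Lie\chT$, of degrees $d_i\le h$. Let $c_i$ be the class function that restricts to $F_i\circ\ell$. Define $\cW\subset I/J\times\A^l$, with coordinate $\mathsf w$ on $\A^l$, by
\begin{equation}\label{eq:W}
z^{p^m}=\vartheta_1(1+e_1^2\mathsf w),\qquad
e_1^{-d_i-1}\big(c_i(\Nm_{m+1}g)-c_i(\vartheta_1)\big)=0\quad(1\le i\le l).
\end{equation}

We have $\ell(\vartheta_1)=e_1\nu$ with $\nu$ residually regular, and $|p|<|e_1|^{h+1}$. So, given the first equation, the left side of the second is integral and reduces to $dF_i(\nu)\mathsf w$. These linear forms are independent. Hence
\[
\cW_k=\{z^{p^m}=1,\ \mathsf w=0\}.
\]
Near its special fiber, $\cW$ is therefore a flat local complete intersection of relative dimension $\dim I^+/J$.

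The map $(c_i)\colon\chT/W\to\A^l$ is \'etale at $\vartheta_1$, and $\ell$ is injective on the residue disc of $1$. So the locus in $\cW_E$ where $\Nm_{m+1}(g)$ lies in the conjugacy class of $\vartheta_1$ is open and closed, and it contains all integral points. At integral points, \eqref{eq:W} also gives $z\equiv\vartheta$ modulo $e^2$. Hence $\alpha(z)$ is not a power of $1+p$ for any root $\alpha$.

We shrink $\cW$ away from its special fiber so that all these properties hold on $\cW_E$. For the last one, only the finitely many powers relevant to our level are needed.

\subsubsection{The family}
For $g\in\cW_E$ we prescribe lattices as follows.
\begin{itemize}
\item At $q_0$, we require $x\in I$. At $q_j$ for $1<j<n$, we require $x$ to be invertible.
\item Near $q_0$ there is a unique $y\in I^+$ with $y^{-1}g\gamma(y)=z$, to the order needed. At $q_1$ we take the lattice $\varphi(y)q_1^\mu$.
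\item The monodromy of $\varphi(g)$ at $q_n$ is the pullback of $\Nm_{m+1}(g)^p=1$. A $\varphi(g)\gamma$-stable lattice along $q_n$ is determined by its component at one zero. So, as in \S\ref{sec:crys}, the stable lattices of type $\kappa$ form a flag variety. We allow all of them.
\end{itemize}
Let $\cH$ be the flat closure of the resulting set of pairs in $\cW\times L\chG/J$. On $\cH$ we have $g'\in I$, with the same $z$ as $g$. Thus $\partial$ has values in $I^+/J$. The reduced special fiber has $z=1$, so $[\cH_k]$ gives a top cycle on $\rH$.

\begin{prop}\label{prop:packet}
The family $\cH$ satisfies the hypotheses of Lemma \ref{lem:flat} for the stacks $\cX^{\kappa,\tau(\vartheta')}$ with $\vartheta'\in\Sigma$, and
\[
\sum_{\vartheta'\in\Sigma}[\cX_k^{\kappa,\tau(\vartheta')}]=|\Sigma|\,\Tr\big(\beta^{-1}\,t^\mu a_{p^{n-1}\kappa}\cdot[1]\big).
\]
\end{prop}

\begin{proof}
Take an exact solution over a finite flat $\cO$-algebra, and let $N$ be the resulting torsor on the $\eta$-disc, with $p$ inverted. Near $\eta=0$ it has a canonical $\chT$-reduction, given by $y$. Frobenius preserves this reduction.

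Let $N_1$ be the modification of $N$ by $\eta^\mu$ at $\eta=0$. Since $\varphi_0(\eta)$ is a unit times $\eta q_1$, the lattices $\varphi^*N_1$ and $N_1$ agree away from $q_n$. On $N_1/\eta$, the group $\Delta$ acts through $\mu$ and $\gamma$ acts through $\vartheta'=z(1+p)^\mu$.

Iterating Frobenius identifies the fibers of $N_1$ at the zeros of $q_{m+1}$ with its fiber at $0$. So $\vartheta'^{p^m}$ is conjugate to $\Nm_{m+1}(g)$, and hence to $\vartheta_1$. It is also congruent to $\vartheta_1$ modulo $e_1^2$, so it equals $\vartheta_1$. Thus $\vartheta'\in\Sigma$, and $N_1$ is a Wach lattice of level $n$, type $\tau(\vartheta')$ and weight $\kappa$.

This construction is reversible. The action of $\gamma$ on such a Wach lattice gives it a canonical $\chT$-reduction near $0$. Modifying by $\eta^{-\mu}$ recovers $N$ with its $\chB$-reduction at $0$, and $N$ descends to the $v$-disc. Over $\cO'$ the $\chB$-reduction extends integrally, as $\cB$ is proper. The equations \eqref{eq:W} then hold with $\mathsf w$ integral. So Lemma \ref{lem:wach} gives the hypotheses of Lemma \ref{lem:flat}.

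It remains to find the class of $\cH_k$. Take the Gysin fiber over $1$ of the $\chT$-equivariant map $\cW\to I^+/J$, $g\mapsto gz^{-1}$. Its integral points are the $|\Sigma|$ constants $z$ with $z^{p^m}=\vartheta_1$, and the map is \'etale at these points of the generic fiber. Over each of them lies a flag variety with fixed points $q_1^\mu q_n^{w\kappa}$, where the product of the tangent weights is $\sgn(w)\beta$. These points specialize to $t^{\mu+p^{n-1}w\kappa}$. The formula follows.
\end{proof}

\subsection{Brauer characters}\label{ssec:brauer}
The next lemma extends the principal series case of Jantzen's formula \cite{Jan81}.

\begin{lemma}\label{lem:brauer}
We have $\Tr\big(\beta^{-1}\,t^\mu a_{p^{n-1}\kappa}\cdot[1]\big)=\cZ[\ol{W(\lambda)\otimes\sigma(\tau)}]$.
\end{lemma}

\begin{proof}
The ring $\Z[X]$ is free over $\Z[X]^W$, and the pairing $\mathcal A(ff')/a_\rho$ is perfect \cite[Proposition 1.6]{KL87}. Let $f_i,f_i^*$ be dual bases. By independence of characters, $\sum_if_i\,w(f_i^*)$ equals $a_\rho$ for $w=1$ and $0$ otherwise. Put
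\[
f=t^\mu a_{p^{n-1}\kappa}/a_\rho,\qquad \delta=\sum_if_i\,\varphi(f_i^*).
\]
By \eqref{eq:flag}, our class is $\sum_iff_i\cdot[\cB]\bu f_i^*$. By \eqref{eq:master}, its trace is $\cZ(\mathcal A(f\delta)/a_\rho)$.

We evaluate $\mathcal A(f\delta)/a_\rho$ at a semisimple class of $G(\F_p)$. This class lifts to a point of $(T/W)(\ol\Q_p)$ fixed by the $p$-th power map. The value depends only on the restriction of $f\delta$ to the scheme-theoretic fiber $\Xi\subset T$ over that point.

The scheme $T\times_{T/W}T$ is reduced. On it, $\sum f_i\otimes f_i^*$ equals $a_\rho$ on the diagonal and vanishes on the other components. Its pullback to $\Xi$ along $s\mapsto(s,s^p)$ is $\delta$. So $\delta$ vanishes on $\Xi$ near each point with $s^p\ne s$.

Suppose $s^p=s$. Use logarithmic coordinates $\mathsf x$ at $s$. Let $P_i$ be basic invariants, of degrees $n_i$, for the reflection group $W_s$. The determinant of
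\[
\int_0^1\partial_jP_i\big(\mathsf x'+r(\mathsf x-\mathsf x')\big)\,dr
\]
vanishes on the graphs of the $w\ne1$ in $W_s$. On the diagonal it is the Jacobian, which is a unit times $a_\rho$. Putting $\mathsf x'=p\mathsf x$ and using homogeneity, we find that near $s$ in $\Xi$,
\[
\delta=a_\rho\prod_i\frac{p^{n_i}-1}{n_i(p-1)}=a_\rho\,\frac{|\cB_s(\F_p)|}{|W_s|}.
\]
Here $\cB_s$ is the flag variety of the centralizer of $s$. So the value of $\mathcal A(f\delta)/a_\rho$ is
\[
\sum_{s\in\Xi,\ s^p=s}f(s)\,|\cB_s(\F_p)|
=\sum_{s\in\Xi,\ s^p=s}\chi(\lambda)(s)\,\mu(s)\,p^{(n-1)\dim\cB_s}|\cB_s(\F_p)|.
\]
The last two factors multiply to $|\cB_s(\Z/p^n)|$. By the fixed point formula for an induced character, this is the Brauer character of $W(\lambda)\otimes\sigma(\tau)$.
\end{proof}

\subsection{Separating the packet}\label{ssec:separate}
By Proposition \ref{prop:packet} and Lemma \ref{lem:brauer}, Theorem \ref{thm:main}(2) follows from the next statement.

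\begin{prop}\label{prop:separate}
The cycle $[\cX_k^{\kappa,\tau(\vartheta')}]$ does not depend on $\vartheta'\in\Sigma$.
\end{prop}

\subsubsection{Diagonalization on a small disc}
Give $v^j$ in the root space of $\alpha$ the \emph{degree} $hj-\langle\rho,\alpha\rangle$, and in a torus direction the degree $hj$. All monomials of $I^+$ have positive degree.

For $c\in\{e,e^2\}$, put $u=v/c^h$ and $\mathrm{sc}_c(g)=c^{-\rho}g(c^hu)c^\rho$. This multiplies the coordinates of degree $r$ by $c^r$. The automorphism $\gamma$ acts on $\cO'[[u]]$, and acts trivially modulo $e$.

\begin{lemma}\label{lem:diag}
Let $g\in\chG(\cO'[[u]])$ have $g(0)\in\chB$ and $z\equiv\vartheta$ modulo $e^2$. Suppose $g\equiv\mathsf t_0$ modulo $e^r$, where $r\ge1$ and $\mathsf t_0\in\chT(\cO'[[u]])$ is trivial modulo $e$. Then there is $y\equiv1$ modulo $e^{r-1}$, with $y(0)\in\chN$, such that $y^{-1}g\gamma(y)$ lies in $\chT(\cO'[[u]])$ and is congruent to $\mathsf t_0$ modulo $e^r$.
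\end{lemma}

\begin{proof}
Both $g$ and $\gamma$ are trivial modulo $e$. So twisted conjugation by an element that is trivial modulo $e^{r-1}$ does not change $g$ modulo $e^r$.

We remove the root coordinates of $z^{-1}g$ in order of increasing degree. Each is divisible by $e^r$. Conjugating by the root element with coordinate $au^j$ changes it by $\big((1+p)^{(p-1)j}-\alpha(z)^{-1}\big)a$, and otherwise changes only terms of higher degree. The factor is a unit times $e$, so we can solve with $a\in e^{r-1}\cO'$.
\end{proof}

Let $g\in I(\cO')$ with $z\equiv\vartheta$ modulo $e^2$. Apply the lemma to $\mathrm{sc}_e(g)$ with $r=1$. We obtain
\begin{equation}\label{eq:diag}
y^{-1}g\gamma(y)=\mathsf t,\qquad\mathrm{sc}_e(y)\text{ and }\mathrm{sc}_e(\mathsf t)\text{ integral}.
\end{equation}
For $j\le m+1$, the zeros of $q_j$ satisfy $|v|\le|e|^{p-1}<|e|^{2h}$. So $\Nm_j(g)$ is conjugate to $\nu_j(g):=\Nm_j(\mathsf t)\in\chT(\cO')$.

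Put $b=p^{j-1}$. In the variable $u=v/e^{2h}$, the monic rescaling of $q_j$ is congruent to $u^b$ modulo $p/e^{2hb}$. This modulus is divisible by $e^{2b}$, as $p-1\ge2h+2$. Hence
\[
\nu_j(g)\equiv z^b\equiv\vartheta^b\mod e^{2b}.
\]
Distinct $W$-conjugates of $\vartheta^b$ are at distance $|e|^b$. So this congruence singles out $\nu_j(g)$ among the conjugates of $\Nm_j(g)$ in $\chT$. In particular, $\nu_j(g)$ depends only on $g$ modulo $J$, and it can be computed from any diagonalization that is integral after $\mathrm{sc}_{e^2}$.

Let $\av_j(f)$ be the average of $f$ over the zeros of $q_j$, and put
\[
L_j(g)=p^{1-j}\log\nu_j(g)=\av_j(\log\mathsf t),\qquad\Lambda=\av_1+\dots+\av_{m+1}.
\]

\begin{lemma}\label{lem:av}
(1) We have $\Lambda(\Z_p[[v]])\subset\Z_p$, and $\Lambda(v^{p^i})\equiv m-i$ modulo $p$ for $0\le i\le m$.

(2) We have $|\Lambda(f)|<|e_1|^{-1}$ for $f\in\cO'[[v/e^{2h}]]$.
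\end{lemma}

\begin{proof}
Put $b=p^{j-1}\le p^m$. The different of $\Z_p[v]/q_j$ has exponent $b(j-1)+\frac{p-2}{p-1}(b-1)$. Therefore
\[
\ord_p\av_j(v^r)\ \ge\ \Big\lceil\frac1b\Big(r-\frac{b-1}{p-1}\Big)\Big\rceil\ \ge\ \max\Big(0,\ \frac rb-\frac1{p-1}\Big).
\]
This gives the integrality. Also $\ord_p(e^{2hr})\le\frac{2h}{p-1}\cdot\frac rb$. So
\[
\ord_p\av_j(v^r/e^{2hr})\ge-\frac{2h}{(p-1)^2}>-\frac1{p-1},
\]
which gives (2).

Finally, $v^{p^i}\equiv\varphi_0^i(v)$ modulo $p$, and $\Lambda(\varphi_0^iv)=\av_1(v)+\dots+\av_{m+1-i}(v)$. We have $\av_1(v)=-p$, and $\av_j(v)=1-p$ for $j\ge2$.
\end{proof}

\subsubsection{The perturbation}
Fix $1\le i\le m$ and put $N=p^{m+1-i}$, so that $|e_i|=|e|^N$. Take the level $J$ trivial modulo $v^N$. For $a\in\cO'^{\,l}$ and $y$ as in \eqref{eq:diag}, put
\[
\Pi_\infty=y\,(1+e_iav)\,y^{-1}.
\]
Then $\mathrm{sc}_e(\Pi_\infty)\equiv1$ modulo $e^N$. So the coordinates of $\Pi_\infty$ of degree $r$ lie in $e^{N-r}\cO'$.

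Let $\Pi(g,a)$ be obtained by deleting the coordinates of degree $\ge N$. Then
\begin{equation}\label{eq:Pi}
\Pi\in I^+(\cO'),\qquad\Pi\equiv1\bmod e,\qquad\mathrm{sc}_{e^2}(\Pi)\equiv\mathrm{sc}_{e^2}(\Pi_\infty)\bmod e^{2N}.
\end{equation}
The recursion in Lemma \ref{lem:diag} shows that $\Pi$ is a $\chT$-equivariant rational map $\cW_E\times\A^l_E\dashrightarrow I^+/J$. It is regular at all integral points, and $\Pi(g,0)=1$.

Fix $\vartheta_0\in\Sigma$. On $\cH_E\times\A^l_E$ define a function $\mathsf b$ with values in $\A^l$ by
\begin{equation}\label{eq:b}
z(1+p)^\mu=\vartheta_0\big(1+e_i(\mathsf b+(m-i)a)\big).
\end{equation}

\begin{lemma}\label{lem:AS}
Suppose $(g,x,a)$ is an integral point with $\partial(g,x)=\Pi(g,a)$, and that $\mathsf b$ is integral there. Then $a=\mathsf b-\mathsf b^p$ in the residue field.
\end{lemma}

\begin{proof}
The definition of $\cH$ and the characterization of the $\nu_j$ give
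\[
\nu_1(g')=z(1+p)^\mu,\qquad\nu_{j+1}(g')=\nu_j(g)^p\quad(1\le j\le m),\qquad\nu_{m+1}(g)^p=1.
\]
Put $\mathsf c=\mathsf b+(m-i)a$. Taking logarithms and telescoping, we get
\[
\log(1+e_i\mathsf c)=\sum_{j=1}^{m+1}\big(L_j(g')-L_j(g)\big)=\sum_{j=1}^{m+1}\big(L_j(\Pi g)-L_j(g)\big).
\]

By \eqref{eq:Pi}, the element $y^{-1}\Pi g\gamma(y)$ becomes congruent to $(1+e_iav)\mathsf t$ modulo $e^{2N}$ after applying $\mathrm{sc}_{e^2}$. By Lemma \ref{lem:diag}, $\Pi g$ has a diagonal form $(1+e_iav)\,\mathsf t\,(1+\epsilon)$, where $\epsilon$ has coordinates in $e_i^2\,\cO'[[v/e^{2h}]]$. Hence
\begin{equation}\label{eq:logs}
\log(1+e_i\mathsf c)=\Lambda\log(1+e_iav)+\Lambda\log(1+\epsilon).
\end{equation}

The series $\log(1+\epsilon)$ has coordinates in $p^{1-i}e_1^2\,\cO'[[v/e^{2h}]]$. By Lemma \ref{lem:av}(2), the last term of \eqref{eq:logs} has absolute value $<|p^{1-i}e_1|$.

The series $p^{i-1}e_i^{-p^{i-1}}\log(1+e_iY)$ has integral coefficients and reduces to $Y^{p^{i-1}}-Y^{p^i}$. Multiply \eqref{eq:logs} by $p^{i-1}e_i^{-p^{i-1}}$, reduce, and extract $p^{i-1}$-th roots. By Lemma \ref{lem:av}(1), we obtain
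\[
\mathsf c-\mathsf c^p=(m-i+1)a-(m-i)a^p.
\]
This is the claimed equation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:separate}]
Let $F\subset\cH$ be the locus $\partial=1$. Let $F'$ be the locus $\partial\,\Pi^{-1}=1$ in the open subset of $\cH_E\times\A^l_E$ where $\Pi$ is regular. It carries a $\chT$-equivariant Gysin class. Embed $F'$ in $\cH\times\A^l\times\A^l$ using the coordinates $(a,\mathsf b)$, take the closure, and specialize this class.

Each closed point of the special fiber of the closure is the reduction of an integral point of $F'$ at which $\mathsf b$ is integral. By \eqref{eq:Pi} and Lemma \ref{lem:AS}, it lies in $F_k\times V$, where
\[
V=\{a=\mathsf b-\mathsf b^p\}\cong\A^l_k .
\]
By homotopy invariance, the specialized class is $\alpha\times[V]$ for some
\[
\alpha\in\CH^{\chT}_*(F_k)=\CH_*^{I/J}(F_k).
\]
The map $a\colon V\to\A^l$ is \'etale. So the Gysin restriction to $a=0$ consists of the same class $\alpha$ at each point $\mathsf b\in\F_p^l$.

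We can also restrict to $a=0$ before specializing. Then we get the class $\partial^![\cH_E]$, whose parts are indexed by $\vartheta'=z(1+p)^\mu\in\Sigma$. By \eqref{eq:b}, the function $\mathsf b$ is integral exactly on the parts with $\vartheta'\in\vartheta_0\chT[p^i]$. Its reduction records the coset of $\vartheta'$ modulo $\chT[p^{i-1}]$.

Now push forward to $\cX_{\red}$ and use Lemma \ref{lem:flat}. We find that the sum of the $[\cX_k^{\kappa,\tau(\vartheta')}]$ over a coset of $\chT[p^{i-1}]$ is the same for all cosets contained in $\vartheta_0\chT[p^i]$. This holds for every $\vartheta_0$ and every $i$. By induction on $i$, the cycle is constant on cosets of $\chT[p^i]$. The case $i=m$ is the proposition.
\end{proof}

\appendix

\section{The dimension of the reduced stack}\label{app}

\subsection{Statement}
The following is due to Emerton--Gee \cite{EG23} for general linear groups. For other groups, see the work of Lin \cite{Lin25,Lin26}. We give a uniform proof under our hypothesis on $p$.

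\begin{prop}\label{prop:dim}
If $p>2h+1$, then $\dim\cX_{\red}\le d$.
\end{prop}

The stack $\cX_{\red}$ is of finite type, and its points over finite fields are the $L$-parameters \cite{Lin23}. By Lang--Weil, it suffices to show that there are $O(q^{\dim\chG+d})$ parameters over $\F_q$.

Cocycles valued in the central torus $Z(\chG)$ are tame and have bounded order on inertia, so there are $O(q^{\dim Z(\chG)})$ of them. We may therefore pass to the adjoint group. By Shapiro's lemma, we may then assume that $\chG$ is simple and adjoint, and that the base field is unramified of degree $f$ over $\Q_p$. Frobenius now acts with order at most $3$. With $d$ the dimension of the new flag variety, we must prove the bound $O(q^{\dim\chG+fd})$.

Put $\fg=\Lie\chG$. Since $p>2h+1$, the Killing form is non-degenerate. There is an equivariant exponential which identifies each nilradical, with its Hausdorff group law, with the corresponding unipotent radical \cite[\S5]{Sei00}. It satisfies $\Ad\exp=\exp\operatorname{ad}$.

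\subsection{Optimal filtrations}
We need a form of Kempf's theorem \cite{Kem78}. A real cocharacter $\nu$ defines a grading $\fg_j$ and a filtration $\fg_{\ge j}$, with norm $|\nu|^2=\sum_\alpha\langle\nu,\alpha\rangle^2$. Given finitely many subspaces $\mathfrak s_i\subset\fg$ and numbers $j_i$, call the filtration \emph{adapted} if $\mathfrak s_i\subset\fg_{\ge j_i}$ for all $i$.

\begin{lemma}\label{lem:kempf}
If an adapted filtration exists, then there is a unique one of minimal norm. For any $\nu$ defining it, no non-zero $\xi\in\fg_{<0}$ commutes with the degree $j_i$ components of $\mathfrak s_i$ for all $i$.
\end{lemma}

\begin{proof}
In each maximal torus the adapted cocharacters form a polyhedron, and only finitely many polyhedra occur. So the minimum exists. Any two filtrations are split by a common maximal torus, so strict convexity of the norm gives uniqueness.

Suppose $\xi$ exists. Then $\exp(\xi)$ moves the filtration $\mathsf F$ to a different filtration $\mathsf F'$ of the same norm, and
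\[
\mathfrak s_i\subset(\mathsf F_{\ge j_i}\cap\mathsf F'_{\ge j_i})+\mathsf F_{>j_i}.
\]
In a common torus, move slightly from $\mathsf F$ towards $\mathsf F'$. This gives an adapted filtration of smaller norm, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dim}}

\subsubsection{Linearization}
Split the tame quotient of the Galois group, with generators $\mathsf f$ (Frobenius) and $\mathsf i$ (inertia). For a parameter $\bar r$, the order of $\bar r(\mathsf i)$ divides $p^{6|W|f}-1$. As $p\nmid6|W|$, the unipotent part of $\bar r(\mathsf f)$ commutes with $\bar r(\mathsf i)$. So the image of $\bar r$ has a normal Sylow $p$-subgroup. Let $r_0$ be the tame parameter defined by $\bar r(\mathsf i)$ and the semisimple part of $\bar r(\mathsf f)$.

Fix $r_0$. Let $L$ be the field cut out by $r_0$ and the mod $p$ cyclotomic character $\omega$. Its Galois group $\Theta$ has order prime to $p$. All $\bar r$ giving $r_0$ factor through $\mathcal P\rtimes\Theta$, where $\mathcal P$ is the maximal pro-$p$ quotient of $G_L$. This is a Demushkin group, and by \cite[Chapter VII]{NSW} its Frattini quotient is
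\[
V\cong\F_p\oplus\F_p[\Theta]^f\oplus\F_p(\omega).
\]

Apply the Lazard correspondence to the largest quotient of $\mathcal P$ of exponent $p$ and class $<p$, and lift $V$ equivariantly. Then $\bar r$ is determined by an element $\phi\in\Hom_\Theta(V,\fg)$ with two properties.
\begin{itemize}
\item It lies in the closed cone $\mathcal N$ of maps with image in the nilradical of a Borel subalgebra.
\item It satisfies a Lie relation $R(\phi)=R_2(\phi)+R_3(\phi)+\dots=0$ of degree $<p$, with values in the eigenspace $\fg^\omega$.
\end{itemize}
Here $R_2\in\Lambda^2V$ is dual to the cup product, so it is non-degenerate. We can therefore write $V=V_0\oplus V_1\oplus V_2$, with summands as displayed above, so that $R_2\in V_0\wedge V_2+\Lambda^2V_1$.

Let $X_{r_0}=\mathcal N\cap\{R=0\}$. Let $H$ be the connected centralizer of $r_0$, with Lie algebra $\fh$. Let $S$ be any torus in $H$ that acts trivially on $\fh\oplus\fg^\omega$. We claim that
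\begin{equation}\label{eq:dimX}
\dim X_{r_0}\le\dim H+fd-\dim S .
\end{equation}

\subsubsection{Passage to the quadratic cone}
The subspaces spanned by the $\phi(V_i)$ are $\Theta$-stable. So their optimal filtration, for any choice of the $j_i$, is $\Theta$-stable. Its splittings form a torsor under a unipotent group, so it is split by a real cocharacter of $H$.

Taking all $j_i=1$, we see that $0$ lies in the closure of every $H$-orbit in $\mathcal N$. So every component of $X_{r_0}$ contains $0$. Passing to the tangent cone gives $\dim X_{r_0}\le\dim(\mathcal N\cap\{R_2=0\})$.

Let $Y$ be the set of $\phi$ with $R_2(\phi)=0$ that admit a filtration with $\phi(V_i)\subset\fg_{\ge i}$ for $i=0,1,2$. Adding an element of $\Lie S$ to the $V_0$-component gives a map
\[
(\mathcal N\cap\{R_2=0\})\times\Lie S\to Y.
\]
It is injective by Jordan decomposition. So \eqref{eq:dimX} will follow from $\dim Y\le\dim H+fd$.

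\subsubsection{Smoothness of the strata}
Let $\phi\in Y$, and let $\nu$ be an optimal cocharacter in $H$ for $j_i=i$. We claim that
\[
R_2\colon\ \fh_{\ge0}\oplus\Hom_\Theta(V_1,\fg_{\ge1})\oplus\fg^\omega_{\ge2}\to\fg^\omega_{\ge2}
\]
is smooth at $\phi$. The associated graded of its differential is the differential at the leading term $\phi^0$ of $\phi$.

Suppose this is not surjective in some degree $j\ge2$. Then some non-zero $\omega^{-1}$-eigenvector $\xi\in\fg_{-j}$ is orthogonal to its image. By averaging over $\Theta$, it is also orthogonal to the images of all non-equivariant maps $V_i\to\fg_{i+j-2}$. As $R_2$ is non-degenerate, $\xi$ is orthogonal to $[\phi^0(V_i),\fg_{j-i}]$ for each $i$. So $\xi$ commutes with $\phi^0(V)$, contradicting Lemma \ref{lem:kempf}.

Thus the zero locus has dimension $\dim\fh_{\ge0}+f\dim\fg_{\ge1}$ at $\phi$. Sweeping by $H$ adds at most $\dim\fh/\fh_{\ge0}$. We have $\dim\fg_{\ge1}\le d$, and only finitely many triples $(\fg_{\ge0},\fg_{\ge1},\fg_{\ge2})$ occur up to $H$-conjugacy. This proves \eqref{eq:dimX}.

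\subsubsection{Summation}
The variety $X_{r_0}$ is cut out by equations of bounded degree in a space of bounded dimension. So it has $O(q^{\dim X_{r_0}})$ points, uniformly in $r_0$.

The element $r_0(\mathsf i)$ lies in one of finitely many conjugacy classes. For each value, $r_0(\mathsf f)$ is a semisimple element in one of finitely many cosets of its connected centralizer. By \cite[\S1]{DM94}, it is conjugate into one of finitely many sets $\mathsf f_0S_0$, where $S_0$ is a torus centralizing $\mathsf f_0$ and $r_0(\mathsf i)$.

Partition $\mathsf f_0S_0$ according to the subspaces $\fh$ and $\fg^\omega$. There are finitely many parts. Each lies in finitely many cosets of the largest subtorus $S\subset S_0$ that acts trivially on $\fh\oplus\fg^\omega$. So each part accounts for $O(q^{\dim\chG-\dim H+\dim S})$ parameters $r_0$. Together with \eqref{eq:dimX}, this gives $O(q^{\dim\chG+fd})$ parameters in all. \qed

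\end{document}
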